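\documentclass[leqno,11pt]{amsart}

\usepackage{palatino}
\usepackage[mathcal]{euler}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\swapnumbers

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{definition*}{Definition}

\newcommand{\Compact}{\mathfrak{K}}
\newcommand{\Asym}{\mathfrak{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\temp}{\mathrm{temp}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

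\begin{document}

\title[Tempered Representations and Kasparov's Ring]{Tempered Representations, Kasparov's Representation Ring and the Baum-Connes Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute Kasparov's representation ring $KK^G(\C,\C)$, modulo a nilpotent ideal, for every connected real reductive group $G$, including the groups with property (T). The main step is to show that a Fredholm representation that is tempered and has zero index over a maximal compact subgroup is nilpotent. This is deduced from the Connes-Kasparov isomorphism by means of invariant order zero pseudodifferential operators. We prove a related nilpotence theorem for all exact locally compact groups. It implies that every exact, $K$-amenable group satisfies the Baum-Connes conjecture with coefficients. The same method proves the conjecture for every amenable action of an exact group on a separable $C^*$-algebra.
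\end{abstract}

\maketitle

\section{Introduction}

Some forty years ago, Gennadi Kasparov \cite{KasICM,Kas88} attached to each locally compact group $G$ a commutative ring
\[
R(G)=KK^G(\C,\C).
\]
Its elements are homotopy classes of \emph{Fredholm representations}. These are pairs of unitary representations of $G$ that are intertwined, modulo compact operators, by a Fredholm operator. For a compact group one recovers the usual representation ring. For an almost-connected Lie group $G$ with maximal compact subgroup $K$, Kasparov constructed an idempotent $\gamma\in R(G)$ for which restriction to $K$ gives an isomorphism
\[
\gamma R(G)\stackrel\cong\longrightarrow R(K).
\]
The ring $R(G)$ acts on the $K$-theory of every reduced crossed product $A\rtimes_rG$, and the range of $\gamma$ is the range of the Baum-Connes assembly map. The \emph{Connes-Kasparov isomorphism} \cite{Was87,Laf02,CEN03} says that $\gamma$ acts as the identity when $A=\C$.

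For $SO(n,1)$ and $SU(n,1)$ it is known that $\gamma=1$, so that $R(G)\cong R(K)$; see \cite{Kas84,JK95}. The remaining noncompact simple Lie groups have Kazhdan's property (T), which forces $\gamma\ne1$. As far as we know, the ring $R(G)$ has not been determined for any of them, even up to nilpotent elements.

Peter DeBello and Nigel Higson \cite{DH25} have recently restated the Connes-Kasparov isomorphism as an identification of $R(K)$ with the $K$-theory of invariant order zero pseudodifferential operators. Their work, and its continuation in \cite{BHY24}, exhibits $R(K)$ as a $K$-theoretic summary of the \emph{tempered} representations of $G$. It is natural to ask whether the copy of $R(K)$ inside Kasparov's ring has a similar meaning.

\begin{definition*}
An element of $R(G)$ is \emph{tempered} if it is the class of a Fredholm representation that is weakly contained in the regular representation of $G$. The tempered elements form an ideal $R(G)_{\temp}\subseteq R(G)$.
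\end{definition*}

The element $\gamma$ is tempered, and so $\gamma R(G)\subseteq R(G)_{\temp}$. In this paper we shall prove that the reverse inclusion holds up to nilpotent elements.

\begin{theorem*}[Theorem~\ref{thm-nilpotence} below]
If $G$ is a real reductive group, then the kernel of the restriction map $R(G)_{\temp}\to R(K)$ is a nilpotent ideal.
\end{theorem*}

Property (T), which is the reason that $\gamma\ne1$, now becomes an advantage. It implies that a sufficiently high tensor power of any representation without invariant vectors is tempered, and this gives us access to the whole ring.

\begin{theorem*}[See Theorem~\ref{thm-structure} below]
Let $G$ be a connected, noncompact simple Lie group with finite center and property \textup{(T)}. Restriction to $K$, together with the index on $G$-invariant vectors, defines a surjective ring homomorphism
\[
R(G)\longrightarrow R(K)\times\Z
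\]
whose kernel is a nilpotent ideal.
\end{theorem*}

Theorem~\ref{thm-structure} gives the corresponding result for all connected real reductive groups.

The question of what temperedness implies in $K$-theory is of interest well beyond Lie groups. Following Cuntz \cite{Cun83} and Julg and Valette \cite{JV84}, a locally compact group is said to be \emph{$K$-amenable} if the unit of $R(G)$ is tempered. A group for which $\gamma$ exists and equals $1$ is $K$-amenable, and it also satisfies the Baum-Connes conjecture with coefficients; this is how both properties are obtained for a-T-menable groups \cite{HK01,Tu99}. But $K$-amenability by itself has only been known to identify the $K$-theory of full and reduced crossed products, without computing either. The conjecture is false in general \cite{HLS02}, and counterexamples with trivial coefficients have been announced \cite{OAI26}. We shall prove that for \emph{exact} groups, $K$-amenability is enough.

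\begin{theorem*}[Theorems~\ref{thm-local-nilpotence} and \ref{thm-k-amenable} below]
Let $G$ be a second countable, exact, locally compact group and let $A$ be a separable $G$-$C^*$-algebra. Every tempered element of $R(G)$ acts locally nilpotently on the cokernel of the assembly map
\[
K^{\mathrm{top}}_*(G;A)\longrightarrow K_*(A\rtimes_rG).
\]
If $G$ is $K$-amenable, then the assembly map is an isomorphism for every $A$. If in addition $G$ has a $\gamma$-element, as it does when it is discrete, then $\gamma=1$.
\end{theorem*}

The proof also applies to amenable actions on noncommutative $C^*$-algebras. Tu's theorem \cite{Tu99} covers the actions whose amenability comes from the center of the multiplier algebra, but this leaves out, for instance, the amenable actions of nonamenable groups on simple $C^*$-algebras; see \cite{BEW24,OS21}.

\begin{theorem*}[Theorem~\ref{thm-amenable} below]
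The assembly map is an isomorphism for every amenable action of a second countable, exact, locally compact group on a separable $C^*$-algebra. In particular, for a countable exact group it is an isomorphism whenever the reduced crossed product is nuclear.
\end{theorem*}

Let us describe the arguments and their antecedents. For the first theorem, we observe that a tempered Fredholm representation is automatically a cycle for the $C^*$-algebra of invariant pseudodifferential operators on $G$, with $G$ acting by conjugation. By \cite{DH25}, this algebra is built from $C^*_r(G)$ and from the functions on a sphere of symbols. The Connes-Kasparov isomorphism controls the first piece. The second involves only smaller groups, and it is controlled by induction, in a way that is familiar from Quillen's work on equivariant cohomology \cite{Qui71}.

The extensions involved need not have equivariant completely positive sections, so this reasoning has to take place in $E$-theory. We return to Kasparov's theory by showing that tempered elements annihilate the kernel of the map from $R(G)$ to $E$-theory. That step is modeled on Skandalis's work on $K$-nuclearity \cite{Ska88} and on Thomsen's description of $KK^G$ by completely positive asymptotic morphisms \cite{Tho99}.

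For exact groups we start from Higson's observation \cite{Hig00} that the assembly map can be studied using the space of probability measures on an amenable compact $G$-space. The new ingredient is a law of large numbers. A tempered representation admits an equivariant completely positive map from the functions on the amenable space, and the average of many commuting copies of this map has almost commutative range. The asymptotic commutativity of such averages is a standard fact in quantum statistical mechanics; compare \cite{Sto69}.

We do not decide whether the nilpotent ideals above are zero, and we do not prove the Baum-Connes conjecture with arbitrary coefficients for any group with property (T).

\section{Kasparov Theory and E-Theory}

In this section we shall recall what we need about the two bivariant theories, and then compare them. Throughout the paper, groups are locally compact and second countable, and the arguments of $KK^G$ and $E^G$ are separable $G$-$C^*$-algebras. Tensor products of $C^*$-algebras are maximal. We write $\Sigma=C_0(0,1)$ and $\Sigma B=\Sigma\otimes B$, and we compose morphisms from right to left.

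\subsection{Fredholm representations}
A \emph{Fredholm representation} of $G$ is a pair $(H,F)$. Here $H$ is a separable $\Z/2$-graded Hilbert space carrying a grading-preserving unitary representation $\pi$ of $G$, and $F$ is a bounded, odd, self-adjoint operator. It is required that $F^2-1$ be compact, and that
\[
g\longmapsto \pi(g)F\pi(g)^{-1}-F
\]
be a norm-continuous function with compact values.

The product in $R(G)$ of the classes of $(H_1,F_1)$ and $(H_2,F_2)$ is represented by an operator on $H_1\otimes H_2$. So by Fell's absorption principle, $R(G)_{\temp}$ is an ideal. Restriction to a closed subgroup preserves temperedness. Each group $KK^G(A,B)$ is an $R(G)$-module, and composition is $R(G)$-bilinear.

We shall identify $\Compact(H)$ with $\C$ in the category $KK^G$ by Morita equivalence. We shall also use the description of Kasparov's groups by equivariant quasihomomorphisms \cite{Tho98,Mey00}, in the following form. For every $z\in R(G)$ there are a $G$-$C^*$-algebra $D$, a left-invertible element $\iota\in KK^G(\C,D)$, and equivariant $*$-homomorphisms $f_0,f_1\colon\Compact(L^2(G))\to D$ such that
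\begin{equation}
\label{eq-cuntz-pair}
[f_0]-[f_1]=\iota\circ z .
\end{equation}
(The algebra $D$ is the equivariantly split extension determined by a quasihomomorphism that represents $z$, and $\iota$ is the inclusion of its ideal.)

\subsection{Asymptotic morphisms}
\label{subsec-e-theory}
Let $B$ be a $G$-$C^*$-algebra. Consider the bounded continuous functions $[0,\infty)\to B$ on which $G$ acts continuously in the supremum norm, and denote by $\Asym B$ their quotient by the functions that vanish at infinity. An \emph{asymptotic morphism} from $A$ to $B$ is an equivariant $*$-homomorphism $A\to\Asym B$. It defines an element of $E^G(A,B)$. We shall write $a_t\sim b_t$ to mean that $\|a_t-b_t\|\to0$ as $t\to\infty$.

We shall use the following standard facts; see \cite{CH90,GHT00,Tho98,Tho99}.

\begin{enumerate}[\rm (i)]
\item Two equivariant $*$-homomorphisms $A\to B$ define the same element of $E^G(A,B)$ if and only if they are homotopic as asymptotic morphisms after tensoring with $\Sigma\Compact(L^2(G)\otimes\ell^2)$. A homotopy is an asymptotic morphism into the continuous functions on $[0,1]$ with values in the target algebra.

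\item Every extension of $G$-$C^*$-algebras gives six-term exact sequences in each variable of $E^G$. For a direct sequence $\{A_n\}$, the natural map
\[
E^G(\varinjlim A_n,B)\longrightarrow\varprojlim E^G(A_n,B)
\]
is surjective.

\item There is a functor $KK^G\to E^G$ that is compatible with tensor products. Suppose that an element of $KK^G_1(\C,B)$ is given by an essential projection $P$ on a Hilbert $B$-module $\mathcal E$. Let $\{u_t\}$ be a continuous approximate unit for $\Compact(\mathcal E)$ that asymptotically commutes with $P$ and is asymptotically invariant, uniformly on compact subsets of $G$. Then the image of the element in $E$-theory is, up to sign, the class of the asymptotic morphism $h\mapsto h(u_t)P$ from $\Sigma$ to $\Compact(\mathcal E)$.

\item If $G$ is exact, then $A\mapsto K_*(A\rtimes_rG)$ is a functor on $E^G$, compatibly with Kasparov's descent.
\end{enumerate}

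\subsection{Tempered elements and asymptotically invariant unitaries}
The following way of presenting the elements of $R(G)$ will be used here and again in Section~\ref{sec-exact}.

\begin{definition}
Let $H$ be a unitary representation of $G$. An \emph{asymptotically invariant unitary} on $H$ is a bounded, norm-continuous family
\[
U_t\in1+\Sigma\Compact(H)\qquad(t\ge0)
\]
such that $U_0=1$, such that $U_t^*U_t\sim1\sim U_tU_t^*$, and such that $g(U_t)\sim U_t$ uniformly on compact subsets of $G$.
\end{definition}

Such a family has two interpretations. First, it is an essentially unitary and essentially invariant operator on the Hilbert module $H\otimes\Sigma\otimes C_0(0,\infty)$. By Bott periodicity it therefore defines an element $[U]\in R(G)$. Second, it defines an invariant unitary $U$ in the unitization of $\Asym(\Sigma\Compact(H))$. If we identify $\Sigma$ with the continuous functions on the unit circle that vanish at $1$, then $h\mapsto h(U)$ is an asymptotic morphism from $\Sigma$ to $\Sigma\Compact(H)$. This defines an element $[U]_E\in E^G(\C,\C)$.

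From now on we shall write $L=L^2(G)\otimes\ell^2$, with $G$ acting by left translation.

\begin{lemma}
\label{lem-normal-form}
If $x\in R(G)$ is tempered, then there is an asymptotically invariant unitary $U$ on $L$ such that $[U]=\pm x$ in $R(G)$ and $[U]_E=\pm x$ in $E^G(\C,\C)$.
\end{lemma}

\begin{proof}
Represent $x$ by a tempered Fredholm representation $(H,F)$, with grading operator $\varepsilon$. The corresponding element of $KK^G_1(\C,\Sigma)$ is given by the essential projection
\[
P(s)=\tfrac12(1+\varepsilon\cos\pi s+F\sin\pi s)\qquad(0<s<1).
\]
Choose an approximate unit $\{u_t\}$ for $\Sigma\Compact(H)$ as in item (iii) above, with $u_0=0$, and put
\[
V_t=1+(e^{2\pi iu_t}-1)P .
\]
This is an asymptotically invariant unitary on $H$. Since $h(V)$ is represented by $h(e^{2\pi iu_t})P$, we have $[V]_E=\pm x$. If we deform $u_t$ linearly to the scalar $\chi(t)=\min\{t,1\}$, then we obtain a homotopy of Kasparov cycles from $V$ to $1+(e^{2\pi i\chi}-1)P$. The latter is the product of $P$ with a generator of $K_1(C_0(0,\infty))$. So $[V]=\pm x$.

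It remains to move $V$ to $L$. Since $H$ is weakly contained in the regular representation, there are isometries $H\to L$ that intertwine the two representations as closely as we please on any given compact sets of vectors and of group elements. Choose a sequence of such isometries with mutually orthogonal ranges, and join consecutive ones by rotations. If the sequence improves sufficiently fast, we obtain a norm-continuous family of isometries $W_t\colon H\to L$ with
\[
(gW_t-W_tg)(V_t-1)\sim0\quad\text{and}\quad(gW_t-W_tg)(V_t-1)^*\sim0,
\]
uniformly on compact subsets of $G$. Then
\[
U_t=1+W_t(V_t-1)W_t^*
\]
is an asymptotically invariant unitary on $L$. The same formula, applied to the isometries $(\cos\theta,\,W_t\sin\theta)\colon H\to H\oplus L$, gives a homotopy from $V\oplus1$ to $1\oplus U$. So $[U]=[V]$ and $[U]_E=[V]_E$.
\end{proof}

\subsection{Returning from E-theory to Kasparov theory}

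\begin{proposition}
\label{prop-e-to-kk}
If $z\in R(G)$ maps to zero in $E^G(\C,\C)$, and if $x\in R(G)$ is tempered, then $xz=0$ in $R(G)$.
\end{proposition}

\begin{proof}
Take $f_0$ and $f_1$ as in \eqref{eq-cuntz-pair}, and tensor them with $\Sigma\Compact(L)$. We obtain equivariant $*$-homomorphisms $f_0,f_1\colon A\to B$, with $A$ nuclear, that are homotopic as asymptotic morphisms. It suffices to prove that
\[
x\cdot[f_0]=x\cdot[f_1]\in KK^G(A,B).
\]

By the Choi-Effros theorem, the homotopy is represented by a continuous family of completely positive contractions $\psi_t\colon A\to B[0,1]$. It is asymptotically equivariant, uniformly on compact subsets of $G$. After attaching a linear homotopy at each end of $[0,1]$, we may assume that the values of $\psi_t$ at the two endpoints are exactly $f_0$ and $f_1$, for all $t$.

Let $U$ be as in Lemma~\ref{lem-normal-form}. Since $U_t-1\in\Sigma\Compact(L)$, there are increasing compact sets $C_t\subseteq G$ whose characteristic functions $\chi_t$, acting on $L$, satisfy
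\[
\chi_t(U_t-1)\sim U_t-1\sim(U_t-1)\chi_t .
\]
Since $A$ is separable, we may reparametrize $\psi$ so that
\[
\lim_{t\to\infty}\,\sup_{g\in C_t}\bigl\|g\bigl(\psi_t(g^{-1}a)\bigr)-\psi_t(a)\bigr\|=0\qquad\forall a\in A .
\]

Put $B'=B[0,1]\otimes\Sigma\otimes C_0(0,\infty)$ and let $\mathcal E=L\otimes B'$, with the diagonal action of $G$. Regard the elements of $\mathcal E$ as functions of $g\in G$ and $t>0$, and define
\[
\bigl(\Theta(a)\eta\bigr)(g,t)=g\bigl(\psi_t(g^{-1}a)\bigr)\,\eta(g,t).
\]
The map $\Theta$ is a completely positive contraction from $A$ to the adjointable operators on $\mathcal E$, and it is \emph{exactly} equivariant. By the choices made above,
\begin{equation}
\label{eq-theta}
\Theta_t(a)(U_t-1)\sim\psi_t(a)\otimes(U_t-1)\sim(U_t-1)\Theta_t(a).
\end{equation}
The Stinespring construction gives a countably generated $G$-Hilbert $B'$-module $\mathcal E\oplus\mathcal E'$ and a covariant representation $\rho$ of $A$ on it whose compression to $\mathcal E$ is $\Theta$. We claim that $\rho$ and $U\oplus1$ form a cycle for $KK^G(A,B')$.

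The operator $\Theta(a)$ is multiplication by a bounded continuous $B[0,1]$-valued function. So if $k\in\Sigma\Compact(L)\otimes C_0(0,\infty)$, viewed as an operator on $\mathcal E$ and extended by zero, then $k^*\Theta(a^*a)k$ is compact. Hence $\rho(a)k$ and $k\rho(a)$ are compact. This proves essential unitarity and essential invariance. It also shows that the commutator $[\rho(a),U\oplus1]$ is compact after it is cut off to any bounded range of $t$. So we need only show that the commutator tends to zero as $t\to\infty$.

For its compression to $\mathcal E$, this is \eqref{eq-theta}. If $\rho_{21}(a)$ denotes the component of $\rho(a)$ from $\mathcal E$ to $\mathcal E'$, then
\[
\|\rho_{21}(a)_t(U_t-1)\|^2=\bigl\|(U_t-1)^*\bigl(\Theta_t(a^*a)-\Theta_t(a)^*\Theta_t(a)\bigr)(U_t-1)\bigr\|,
\]
and this tends to zero by \eqref{eq-theta} and the asymptotic multiplicativity of $\psi$. The other off-diagonal component is handled in the same way, and the claim is proved.

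Now evaluate the cycle at the endpoint $i\in\{0,1\}$. There $\Theta(a)=f_i(a)\otimes1$, which is multiplicative. So $\mathcal E'$ splits off as a degenerate cycle, and what is left is the external product of $f_i$ with $U$. We have therefore constructed a homotopy that shows that $[U]\cdot[f_0]=[U]\cdot[f_1]$, as required.
\end{proof}

\section{Pseudodifferential Operators and the Nilpotence Theorem}

By a \emph{real reductive group} we shall mean a group in Harish-Chandra's class, as in \cite[Sec.\,VII.2]{Kna02}. Thus $\mathfrak g$ is reductive, $G$ has finitely many components and acts on $\mathfrak g_\C$ by inner automorphisms, and the connected subgroup $G_{ss}$ with Lie algebra $[\mathfrak g,\mathfrak g]$ has finite center. Disconnected groups are needed for the induction.

\subsection{The gamma element}
We shall use these facts from \cite[Sec.\,5]{Kas88} about an almost-connected Lie group $G$ with maximal compact subgroup $K$. The element $\gamma\in R(G)$ is a tempered idempotent. Restriction to $K$ is zero on $(1-\gamma)R(G)$, and it maps $\gamma R(G)$ isomorphically onto $R(K)$. The $\gamma$-element is preserved by restriction to closed, almost-connected subgroups, and by pullback along surjections with compact kernel.

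\begin{definition}
For a real reductive group $G$ we shall write
\[
I(G)=(1-\gamma)R(G)_{\temp}.
\]
This is the kernel of the restriction map $R(G)_{\temp}\to R(K)$.
\end{definition}

\begin{theorem}
\label{thm-nilpotence}
If $G$ is a real reductive group, then $I(G)^n=0$ for some $n$.
\end{theorem}

The proof will occupy the rest of this section. The Connes-Kasparov isomorphism enters through the following well-known consequence, in which $j_r$ denotes reduced descent.

\begin{lemma}
\label{lem-connes-kasparov}
If $G$ is a real reductive group, then $j_r(\gamma)$ is the unit of the ring $KK(C^*_r(G),C^*_r(G))$.
\end{lemma}

\begin{proof}
By the Connes-Kasparov isomorphism \cite{CEN03}, the idempotent $1-j_r(\gamma)$ acts as zero on $K_*(C^*_r(G))$. The $C^*$-algebra $C^*_r(G)$ is of type I. So by the universal coefficient theorem \cite{RS87}, the elements that act as zero on $K$-theory form an ideal of square zero.
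\end{proof}

\begin{lemma}
\label{lem-parabolic}
Let $P=MAN$ be the Langlands decomposition of a parabolic subgroup of a real reductive group, possibly the whole group. The restriction map $R(P)\to R(M)$ is injective.
\end{lemma}

\begin{proof}
The identity map of $P$ is homotopic through group homomorphisms to the projection onto $M$. Indeed we may first contract $N$ using conjugation by a one-parameter subgroup of $A$, and then contract the factor $A$ in $M\times A$. So every element of $R(P)$ is the pullback of its restriction to $M$.
\end{proof}

\begin{lemma}
\label{lem-product-form}
Let $G$ be a real reductive group. There are a real reductive group $G'$ with Lie algebra $[\mathfrak g,\mathfrak g]$, a compact torus $T$, and an injective ring homomorphism $R(G)\to R(G'\times T)$ that maps $I(G)$ into $I(G'\times T)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-parabolic}, applied to $P=G$, we may assume that $G$ has compact center. Let $T$ be the identity component of the center. The compact Lie group $G/G_{ss}$ has a finite subgroup that meets each of its components; let $G'$ be the inverse image of this subgroup in $G$. The multiplication map $G'\times T\to G$ is surjective with finite kernel. Pullback along it preserves temperedness and $\gamma$. It is injective because passage to the vectors fixed by the kernel is a left inverse.
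\end{proof}

\emph{For the rest of this section we shall assume that $G=G'\times T$, as in the lemma, and that the Lie algebra $\mathfrak g'$ of $G'$ is nonzero.}

\subsection{The pseudodifferential extension}
Denote by $\Psi$ the operator norm-closure of the algebra of properly supported, right-invariant, classical pseudodifferential operators of order zero on $G'$. Denote by $S$ the sphere of rays in the dual of $\mathfrak g'$. The results of \cite[Sec.\,3]{DH25}, applied with the trivial compact subgroup, show that $\Psi$ is a unital $C^*$-subalgebra of the multiplier algebra of $C^*_r(G')$, and that the principal symbol gives an extension
\begin{equation}
\label{eq-psdo-extension}
0\longrightarrow C^*_r(G')\stackrel i\longrightarrow\Psi\longrightarrow C(S)\longrightarrow0 .
\end{equation}

We let $G'$ act on $\Psi$ by conjugation with left translations, and we let $T$ act trivially. Conjugation acts continuously on complete symbols, and so this is a continuous action. The extension \eqref{eq-psdo-extension} is equivariant for the coadjoint action on $S$. We shall denote by
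\[
u\colon\C\longrightarrow\Psi
\]
the inclusion of the unit. It is the availability of this equivariant map that makes $\Psi$ more useful to us than $C^*_r(G')$.

Every tempered representation $\pi$ of $G$ restricts to a nondegenerate representation of $C^*_r(G')$, and so it gives a unital, covariant representation of $\Psi$.

\begin{lemma}
\label{lem-commutators}
If $(H,F)$ is a tempered Fredholm representation of $G$, then $[\pi(a),F]$ is compact for every $a\in\Psi$.
\end{lemma}

\begin{proof}
If we average the operators $\pi(g)F\pi(g)^{-1}$ against a smooth, compactly supported probability density on $G'$, then we change $F$ by a compact operator. So we may assume that
\[
\|[\pi(g),F]\|\le C\,|g|\qquad(g\in G'),
\]
where $|g|$ is the distance from $g$ to $e$ in a left-invariant Riemannian metric.

It suffices to treat a properly supported pseudodifferential operator $a$. It is given by convolution with a compactly supported distribution $k$. Away from $e$ this distribution is a smooth function, and $|k(g)|\le C'|g|^{-d}$ with $d=\dim G'$. The product of $k$ with any smooth function that vanishes at $e$ is the kernel of an operator of order $-1$, and is therefore an integrable function. Apply this to the function $g\mapsto\langle w,[\pi(g),F]v\rangle$, where $v$ and $w$ are smooth vectors. We find that
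\[
[\pi(a),F]=\int_{G'\setminus\{e\}}k(g)\,[\pi(g),F]\,dg .
\]
The integrand is norm-continuous and compact-operator-valued, and its norm is $O(|g|^{1-d})$. So the integral converges in norm to a compact operator.
\end{proof}

\begin{proposition}
\label{prop-extension-to-psi}
For every $z\in I(G)$ there is an element $\widetilde z\in KK^G(\Psi,\C)$ such that
\[
\widetilde z\circ u=z\quad\text{and}\quad\widetilde z\circ i=0 .
\]
\end{proposition}

\begin{proof}
Write $z=(1-\gamma)x$, where $x$ is the class of a tempered Fredholm representation $(H_2,F_2)$. Represent $1-\gamma$ by a Fredholm representation $(H_1,F_1)$ on which $T$ acts trivially. Then $z$ is represented by a Kasparov product $(H,F)$ with $H=H_1\otimes H_2$, which is tempered. By Lemma~\ref{lem-commutators}, the representation of $\Psi$ on $H$ makes $(H,F)$ a cycle for $KK^G(\Psi,\C)$. Let $\widetilde z$ be its class. Then $\widetilde z\circ u=z$.

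Write $B=C^*_r(G')$. The formula $g\cdot b=bg^{-1}$, for $g\in G'$, makes $B$ into an equivariant Morita equivalence from $B$ with the trivial action to $B$ with the conjugation action (we let $T$ act trivially). Compose $\widetilde z\circ i$ with this equivalence. Under the identification $B\otimes_BH\cong H$ the group $G'$ acts trivially, and $T$ acts as before. So the composition is the pullback to $G$ of the class
\[
[H,F]\in KK^T(B,\C),
\]
and it suffices to show that this class is zero.

The element $j_r(1-\gamma)\in KK(B,B)$ is represented by $F_1\otimes1$ on the module $H_1\otimes B$, and $(H_1\otimes B)\otimes_BH_2\cong H$. The operator $F$ is an $F_2$-connection for this decomposition, because it is one for the decomposition $H=H_1\otimes H_2$ and because $F_2$ commutes with $B$ modulo compact operators. The graded commutator of $F$ with $F_1\otimes1$ is positive modulo compact operators. Hence
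\[
[H,F]=[H_2,F_2]\circ j_r(1-\gamma)\in KK^T(B,\C),
\]
and this is zero by Lemma~\ref{lem-connes-kasparov}.
\end{proof}

\subsection{The sphere of symbols}
We shall identify $S$ with the set of rays in $\mathfrak g'$ using the Killing form.

\begin{lemma}
\label{lem-stratification}
There are closed invariant subsets
\[
S=S_0\supseteq S_1\supseteq\cdots\supseteq S_r=\emptyset
\]
such that each $S_k\setminus S_{k+1}$ is a finite disjoint union of relatively open invariant sets, each of which admits a continuous equivariant map to a homogeneous space $G/Q$. Here $Q$ is either a proper parabolic subgroup of $G$, or the centralizer in $G$ of a nonzero elliptic element of $\mathfrak g'$.
\end{lemma}

\begin{proof}
Write a nonzero element of $\mathfrak g'$ as the sum $X=X_e+X_h+X_n$ of its commuting elliptic, hyperbolic and nilpotent parts. Define a proper parabolic subalgebra $\mathfrak q(X)\subseteq\mathfrak g'_\C$ as follows.
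\begin{enumerate}[\rm (i)]
\item If $X_e\ne0$, it is the sum of the nonnegative eigenspaces of $\ad(iX_e)$.
\item If $X_e=0$ and $X_h\ne0$, it is the sum of the nonnegative eigenspaces of $\ad(X_h)$.
\item If $X$ is nilpotent, it is the Jacobson-Morozov parabolic subalgebra of $X$.
\end{enumerate}
This depends only on the ray through $X$. It defines an equivariant, semialgebraic map from $S$ to the variety of parabolic subalgebras of $\mathfrak g'_\C$. The group $G$ has finitely many orbits on that variety \cite{Wol69}, and they are semialgebraic and locally closed.

In cases (ii) and (iii) the stabilizer of $\mathfrak q(X)$ is a proper parabolic subgroup of $G$. In case (i), an element of $G$ that normalizes $\mathfrak q(X)$ also normalizes its complex conjugate, which is the opposite parabolic subalgebra. Since $G$ acts by inner automorphisms of $\mathfrak g_\C$, the stabilizer is therefore the centralizer of $X_e$.

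Given a closed, invariant, semialgebraic set $S_k$, remove from it all the points that have a neighborhood in $S_k$ on which $\mathfrak q$ is continuous and takes values in a single orbit. Let $S_{k+1}$ be what remains. It is again closed, invariant and semialgebraic. Now $S_k$ can be partitioned into finitely many semialgebraic sets on each of which $\mathfrak q$ is continuous and takes values in a single orbit, and $S_{k+1}$ is contained in the union of their frontiers. So $\dim S_{k+1}<\dim S_k$ if $S_k$ is nonempty; see \cite[Ch.\,2]{BCR98}. The process therefore terminates.
\end{proof}

\subsection{Proof of the nilpotence theorem}
We shall argue by induction on the dimension of $[\mathfrak g,\mathfrak g]$. By Lemma~\ref{lem-product-form} it suffices to treat groups of the form $G=G'\times T$. If $\mathfrak g'=0$, then $G$ is compact and $I(G)=0$. So assume that $\mathfrak g'\ne0$.

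Let $Q$ be one of the finitely many subgroups that occur in Lemma~\ref{lem-stratification}. If $Q$ is the centralizer of an elliptic element, then it is a real reductive group whose derived Lie algebra has smaller dimension than $\mathfrak g'$, and restriction maps $I(G)$ into $I(Q)$. If $Q=MAN$ is parabolic, then the same is true of $M$. So by the induction hypothesis and Lemma~\ref{lem-parabolic}, there is an integer $m$ such that $I(G)^m$ restricts to zero in every $R(Q)$.

Suppose that a locally compact $G$-space $X$ admits a continuous equivariant map to $G/Q$. Then $C_0(X)$ is induced from a $Q$-$C^*$-algebra $D$. For $y\in R(G)$, the element $y\cdot1_{C_0(X)}$ is induced from $y|_Q\cdot1_D$; see \cite[Sec.\,3]{Kas88}. Hence $I(G)^m$ annihilates $1_{C_0(X)}$, and so it annihilates $E^G(\C,C_0(X))$. It now follows from Lemma~\ref{lem-stratification} and the exact sequences in $E$-theory that
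\[
I(G)^{mr}\cdot E^G(\C,C(S))=0 .
\]

Let $y\in I(G)^{mr}$. The element $y\cdot u\in E^G(\C,\Psi)$ maps to zero in $E^G(\C,C(S))$. So by the exact sequence associated to \eqref{eq-psdo-extension}, we can write $y\cdot u=i\circ w$ for some $w\in E^G(\C,C^*_r(G'))$. If $z\in I(G)$, and if $\widetilde z$ is as in Proposition~\ref{prop-extension-to-psi}, then
\[
yz=\widetilde z\circ(y\cdot u)=\widetilde z\circ i\circ w=0\quad\text{in $E^G(\C,\C)$.}
\]
So $I(G)^{mr+1}$ maps to zero in $E$-theory. The elements of $I(G)$ are tempered, and therefore $I(G)^{mr+2}=0$ by Proposition~\ref{prop-e-to-kk}. This proves Theorem~\ref{thm-nilpotence}. \qed

\medskip

One consequence is a characterization of $\gamma$ that makes no mention of the symmetric space or of Dirac operators.

\begin{corollary}
Let $G$ be any real reductive group. If $\beta\in R(G)$ is tempered and restricts to $1\in R(K)$, then $\beta^n=\gamma$ for all sufficiently large $n$.
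\end{corollary}

\begin{proof}
We have $\beta=\gamma+z$ with $z\in I(G)$. Since $\gamma z=0$, it follows that $\beta^n=\gamma+z^n$.
\end{proof}

\section{The Representation Ring of a Reductive Group}

In this section $G$ will be a \emph{connected} real reductive group with maximal compact subgroup $K$. We shall extend our computation from the tempered ideal to all of $R(G)$.

\subsection{Invariant vectors}
By the \emph{simple factors} of $G$ we mean the connected normal subgroups that correspond to the simple ideals of $\mathfrak g$. Let $G_1,\dots,G_m$ be the noncompact simple factors that have property (T). The other noncompact simple factors are locally isomorphic to groups $SO(n,1)$ or $SU(n,1)$.

\begin{definition}
Let $J\subseteq\{1,\dots,m\}$. We shall denote by $G^J$ the quotient of $G$ by $\prod_{j\in J}G_j$, and by $K^J$ the image of $K$ in $G^J$. We shall denote by
\[
R_J\subseteq R(G^J)
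\]
the set of classes of Fredholm representations of $G^J$ that have no nonzero $G_j$-invariant vector for any $j\notin J$.
\end{definition}

The group $G_j$ has no nontrivial finite-dimensional unitary representations. So if a unitary representation has no nonzero $G_j$-invariant vector, then neither does its tensor product with any other. It follows that $R_J$ is an ideal. It contains $R(G^J)_{\temp}$.

By property (T) there is a projection $p_j$ in the full $C^*$-algebra of $G_j$ that acts in each unitary representation as the projection onto the invariant vectors. In a Fredholm representation $(H,F)$ of $G$, the projections $p_j$ commute with $G$ and with one another, and they commute with $F$ modulo compact operators. The same is true in a homotopy. So we may decompose $H$ using the projections
\[
\prod_{j\in J}p_j\prod_{j\notin J}(1-p_j),
\]
and we obtain the following result.

\begin{lemma}
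\label{lem-decomposition}
Every element of $R(G)$ is a sum of pullbacks of elements of the ideals $R_J$. \qed
\end{lemma}

If instead we compress $F$ to the range of $\prod_{j\in J}p_j$ and take the $K^J$-equivariant index, then we obtain an additive map
\[
\ind_J\colon R(G)\longrightarrow R(K^J).
\]
On the pullback of $R_{J'}$, this map is zero unless $J\subseteq J'$, in which case it is the $K^J$-equivariant index of the whole Fredholm representation. Together with Lemma~\ref{lem-decomposition} and the remark about tensor products above, this shows that $\ind_J$ is a unital ring homomorphism.

\subsection{Computation of the ring}
We shall use the uniform form of property (T) that is due to Cowling.

\begin{theorem}[{\cite{Cow79}}]
\label{thm-cowling}
For each connected, noncompact simple Lie group with finite center and property \textup{(T)}, there is a number $p<\infty$ such that every unitary representation without nonzero invariant vectors has a dense set of vectors whose matrix coefficients are in $L^p$. In particular, the tensor product of $k\ge p/2$ such representations is tempered.
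\end{theorem}

\begin{lemma}
\label{lem-powers-tempered}
There is an integer $k$ such that $(R_J)^k\subseteq R(G^J)_{\temp}$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm-cowling}, if $k$ is large, then a product of $k$ elements of $R_J$ is carried by a representation that is tempered on each $G_j$ with $j\notin J$. The adjoint group of any other noncompact simple factor of $G^J$ is a quotient of $G^J$, and it has $\gamma=1$ by \cite{Kas84,JK95}. So, without changing our product, we may multiply it by the pullbacks of these $\gamma$-elements. It is then carried by a representation that is tempered on every simple factor.

Such a representation is tempered. Indeed, $G^J$ is finitely covered by the product of its simple factors and an abelian group, and the reduced $C^*$-algebras of all these groups are nuclear.
\end{proof}

\begin{theorem}
\label{thm-structure}
If $G$ is a connected real reductive group, then the ring homomorphism
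\[
\ind=(\ind_J)\colon R(G)\longrightarrow\prod_{J\subseteq\{1,\dots,m\}}R(K^J)
\]
is surjective, and its kernel is a nilpotent ideal.
\end{theorem}

\begin{proof}
Denote by $\gamma_J$ the $\gamma$-element of $G^J$. Since $\gamma_J\in R_J$, we have
\[
R_J=\gamma_JR(G^J)\oplus(1-\gamma_J)R_J ,
\]
and the first summand is isomorphic to $R(K^J)$. By Lemma~\ref{lem-powers-tempered}, some power of the second summand is contained in $I(G^J)$. So by Theorem~\ref{thm-nilpotence} the second summand is nilpotent. Since $R(G)$ is commutative, the ideal $\mathfrak N\subseteq R(G)$ that is generated by the pullbacks of these finitely many nilpotent ideals is nilpotent. The rings $R(K^J)$ have no nonzero nilpotent elements, and so $\ind(\mathfrak N)=0$.

Pulling back the first summands, we obtain an additive map
\[
\sigma\colon\bigoplus_JR(K^J)\longrightarrow R(G),
\]
and by Lemma~\ref{lem-decomposition} we have $R(G)=\operatorname{Range}(\sigma)+\mathfrak N$. The matrix of $\ind\circ\,\sigma$ is triangular with respect to inclusion of subsets, with identity maps on the diagonal. So $\ind\circ\,\sigma$ is bijective. It follows that $\ind$ is surjective, with kernel $\mathfrak N$.
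\end{proof}

When $G$ is simple with property (T), we have $m=1$, $K^\emptyset=K$ and $K^{\{1\}}=\{e\}$. This is the second theorem in the introduction.

\section{Exact Groups and the Baum-Connes Conjecture}
\label{sec-exact}

In this last section $G$ will be an \emph{exact} group, which means that the reduced crossed product by $G$ preserves short exact sequences. Closed subgroups of almost-connected groups are examples. Nothing from the previous two sections will be used.

\subsection{The defect of the assembly map}
Exactness is equivalent to the existence of an amenable action of $G$ on a compact metrizable space $Y$; see \cite{Oza00,BCL17}. Fix such a space, and denote by $Z$ the compact convex set of probability measures on $Y$. The action on $Z$ is amenable, too. The following result combines Tu's theorem on amenable groupoids with the fact that $Z$ is equivariantly contractible for every compact subgroup of $G$.

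\begin{theorem}[{\cite{Tu99,Hig00}}; see {\cite[Sec.\,1]{CEO04}} for nondiscrete groups]
\label{thm-higson-tu}
For every separable $G$-$C^*$-algebra $A$, both of the maps
\[
K^{\mathrm{top}}_*(G;A)\longrightarrow K^{\mathrm{top}}_*(G;A\otimes C(Z))\longrightarrow K_*\bigl((A\otimes C(Z))\rtimes_rG\bigr)
\]
are isomorphisms. The first is induced by the unit of $C(Z)$, and the second is the assembly map.
\end{theorem}

\begin{definition}
The \emph{defect} of $A$ is the $R(G)$-module
\[
\Def(G;A)=\operatorname{Kernel}\Bigl(K_*(A\rtimes_rG)\longrightarrow K_*\bigl((A\otimes C(Z))\rtimes_rG\bigr)\Bigr).
\]
\end{definition}

By Theorem~\ref{thm-higson-tu} and the naturality of assembly, the assembly map for $A$ is injective, and $K_*(A\rtimes_rG)$ is the direct sum of its range and $\Def(G;A)$.

We shall use two further observations about $Y$ and $Z$. First, any point $y_0\in Y$ determines a unital, covariant representation
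\begin{equation}
\label{eq-orbit-map}
M\colon C(Y)\longrightarrow\mathfrak B(L^2(G)),\qquad(M(f)\eta)(g)=f(gy_0)\eta(g).
\end{equation}
Second, $Z$ has the following universal property.

\begin{lemma}
\label{lem-universal}
Let $C$ be a unital, commutative $G$-$C^*$-algebra. If there is an equivariant, unital, positive map $C(Y)\to C$, then there is an equivariant, unital $*$-homomorphism $C(Z)\to C$.
\end{lemma}

\begin{proof}
Composition with the positive map sends characters of $C$ to states of $C(Y)$. This is a continuous equivariant map from the spectrum of $C$ to $Z$.
\end{proof}

\subsection{A law of large numbers}
The next result shows that the commutativity hypothesis in Lemma~\ref{lem-universal} can be dropped, as far as $K$-theory is concerned, if we are willing to take tensor powers.

\begin{proposition}
\label{prop-lln}
Let $D$ be a separable, unital $G$-$C^*$-algebra that admits an equivariant, unital, completely positive map $\varphi\colon C(Y)\to D$. For each $\xi\in\Def(G;A)$ there is an integer $n$ such that $\xi$ maps to zero in $K_*((A\otimes D^{\otimes n})\rtimes_rG)$.
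\end{proposition}

\begin{proof}
Let $D^{\otimes\infty}$ be the direct limit of the algebras $D^{\otimes n}$, with the diagonal action of $G$. Let $\varphi_k\colon C(Y)\to D^{\otimes\infty}$ be the copy of $\varphi$ in the $k$-th factor, and put
\[
\Phi_n=\frac1n(\varphi_1+\cdots+\varphi_n).
\]
Different factors commute, and so
\[
\bigl\|[\Phi_n(f),\Phi_n(f')]\bigr\|\le\frac2n\,\|f\|\,\|f'\|\qquad\forall f,f'\in C(Y).
\]
In addition, $\|\Phi_{n+1}-\Phi_n\|\to0$. So by linear interpolation we obtain an equivariant, unital, positive map $C(Y)\to\Asym(D^{\otimes\infty})$ whose range generates a commutative $C^*$-algebra. By Lemma~\ref{lem-universal} there is a unital asymptotic morphism from $C(Z)$ to $D^{\otimes\infty}$.

It follows that the inclusion $A\to A\otimes D^{\otimes\infty}$ factors in $E^G$ through the inclusion $A\to A\otimes C(Z)$. Hence $\xi$ maps to zero in
\[
K_*\bigl((A\otimes D^{\otimes\infty})\rtimes_rG\bigr)\cong\varinjlim_nK_*\bigl((A\otimes D^{\otimes n})\rtimes_rG\bigr).
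\]
The isomorphism holds because the maps in the direct system are injective, and the reduced crossed product preserves increasing unions.
\end{proof}

\subsection{Tempered elements and completely positive maps}

\begin{proposition}
\label{prop-factorization}
Let $x\in R(G)$ be tempered. There are a separable, unital $G$-$C^*$-algebra $D$, an equivariant, unital, completely positive map $C(Y)\to D$, and an element $r\in E^G(D,\C)$ whose composition with the unit $\C\to D$ is the image of $x$ in $E^G(\C,\C)$.
\end{proposition}

\begin{proof}
Let $U$ be as in Lemma~\ref{lem-normal-form}. Only large values of $t$ matter here, so by polar decomposition we may assume that each $U_t$ is unitary. The representation \eqref{eq-orbit-map} makes $C(Y)$ act by multipliers on $\Sigma\Compact(L)$. Denote by $B$ the unital $G$-$C^*$-algebra $M(C(Y))+\Sigma\Compact(L)$.

Choose a continuous function $q_t\in(0,1)$ that tends to $1$ so slowly that
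\[
(1-q_t)^{-1}\|g(U_t)-U_t\|\longrightarrow0,
\]
uniformly on compact subsets of $G$. Define unital, completely positive maps $\varphi_t\colon C(Y)\to B$ by
\[
\varphi_t(f)=(1-q_t)\sum_{k=0}^\infty q_t^k\,U_t^kM(f)U_t^{-k}.
\]
By shifting the index of summation, we find that
\[
\|U_t\varphi_t(f)U_t^{-1}-\varphi_t(f)\|\le2(1-q_t)\|f\| .
\]
Since $M$ is covariant and $\|g(U_t^k)-U_t^k\|\le k\|g(U_t)-U_t\|$, we also have
\[
\|g(\varphi_t(f))-\varphi_t(gf)\|\le2(1-q_t)^{-1}\|g(U_t)-U_t\|\,\|f\| .
\]
So the maps $\varphi_t$ define an equivariant, unital, completely positive map $C(Y)\to\Asym B$ whose range commutes with the invariant unitary $U\in\Asym B$.

Let $D$ be the $C^*$-algebra generated by this range. Since $\Asym(\Sigma\Compact(L))$ is an ideal in $\Asym B$, the formula $h\otimes d\mapsto h(U)d$ defines an asymptotic morphism from $\Sigma D$ to $\Sigma\Compact(L)$. Its composition with the unit of $D$ represents $[U]_E=\pm x$. Up to sign, its class is the required element $r$.
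\end{proof}

\begin{theorem}
\label{thm-local-nilpotence}
Let $G$ be an exact group and let $A$ be a separable $G$-$C^*$-algebra. If $x\in R(G)$ is tempered and $\xi\in\Def(G;A)$, then $x^n\xi=0$ for some $n$.
\end{theorem}

\begin{proof}
Take $D$ and $r$ as in Proposition~\ref{prop-factorization}. In $E^G(A,A)$, the element $x^n\cdot1_A$ is the composition of the inclusion $A\to A\otimes D^{\otimes n}$ with $1_A\otimes r^{\otimes n}$. Now apply Proposition~\ref{prop-lln}.
\end{proof}

\subsection{K-amenable groups}
A \emph{$\gamma$-element} for a general group $G$ is an element of $R(G)$ that factors through a proper $G$-$C^*$-algebra and acts as the identity on every proper $G$-$C^*$-algebra. Every countable exact group has one \cite{Tu04}.

\begin{theorem}
\label{thm-k-amenable}
If $G$ is exact and $K$-amenable, then the assembly map
\[
K^{\mathrm{top}}_*(G;A)\longrightarrow K_*(A\rtimes_rG)
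\]
is an isomorphism for every separable $G$-$C^*$-algebra $A$. If in addition $G$ has a $\gamma$-element, then $\gamma=1$ in $R(G)$.
\end{theorem}

\begin{proof}
By hypothesis the element $x=1$ is tempered. So $\Def(G;A)=0$ by Theorem~\ref{thm-local-nilpotence}, and this is the first assertion.

For the second, take $D$ and $r$ as in Proposition~\ref{prop-factorization}, with $x=1$. The elements $r^{\otimes n}\in E^G(D^{\otimes n},\C)$ are then compatible with the inclusions $D^{\otimes n}\to D^{\otimes(n+1)}$. By item (ii) in Section~\ref{subsec-e-theory} they come from an element of $E^G(D^{\otimes\infty},\C)$, which is left-inverse to the unit. Composing it with the asymptotic morphism from the proof of Proposition~\ref{prop-lln}, we find that $\C$ is a retract of $C(Z)$ in $E^G$.

Since the action on $Z$ is amenable, $C(Z)$ is a retract in $KK^G$ of a proper $G$-$C^*$-algebra \cite{Tu99}. So $1-\gamma$ annihilates $1_{C(Z)}$, and therefore it maps to zero in $E^G(\C,\C)$. Finally, Proposition~\ref{prop-e-to-kk}, applied with $x=1$, shows that $1-\gamma=0$ in $R(G)$.
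\end{proof}

Conversely, if $\gamma=1$, then $G$ is $K$-amenable \cite{Tu99}. So the two conditions are equivalent for countable exact groups.

\subsection{Amenable actions}
Amenability for actions on general $C^*$-algebras is defined in \cite{AD87,BEW24}. We shall use only the following characterization, which is due to Ozawa and Suzuki \cite{OS21}. An action of $G$ on a separable $C^*$-algebra $A$ is amenable if and only if there is a sequence $\{\eta_k\}$ in the unit ball of the Hilbert $A$-module $L^2(G)\otimes A$ such that
\[
\langle\eta_k,\eta_k\rangle a\to a,\qquad\|a\eta_k-\eta_ka\|\to0\qquad\text{and}\qquad\|g\eta_k-\eta_k\|\to0,
\]
for all $a\in A$, and uniformly for $g$ in compact subsets of $G$. Here $G$ acts diagonally.

\begin{theorem}
\label{thm-amenable}
If an exact group $G$ acts amenably on a separable $C^*$-algebra $A$, then the inclusion $A\to A\otimes C(Z)$ is left-invertible in $E^G$. Consequently the assembly map $K^{\mathrm{top}}_*(G;A)\to K_*(A\rtimes_rG)$ is an isomorphism.
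\end{theorem}

\begin{proof}
Using \eqref{eq-orbit-map}, define completely positive contractions
\[
\varphi_k\colon C(Y)\longrightarrow A,\qquad\varphi_k(f)=\langle\eta_k,(M(f)\otimes1)\eta_k\rangle .
\]
They are asymptotically equivariant, uniformly on compact subsets of $G$. Moreover $[\varphi_k(f),a]\to0$ and $\varphi_k(1)a\to a$ for all $a\in A$.

Let $\{f_i\}$ be a dense sequence in $C(Y)$. The elements $\varphi_l(f_j)$ lie in $A$, so after passing to a subsequence we may assume that
\[
\bigl\|[\varphi_k(f_i),\varphi_l(f_j)]\bigr\|\le2^{-k}\qquad\text{whenever $l<k$ and $i,j\le k$.}
\]
The averages $\Phi_n=\frac1n(\varphi_1+\cdots+\varphi_n)$ then satisfy $[\Phi_n(f),\Phi_n(f')]\to0$ for all $f$ and $f'$. By linear interpolation we obtain an equivariant positive map $\Phi\colon C(Y)\to\Asym A$. Its range generates a commutative $C^*$-algebra that commutes with $A$, and $\Phi(1)a=a$ for all $a\in A$.

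Let $C$ be the quotient of this commutative algebra by the ideal of elements that annihilate $A$. It is a commutative $G$-$C^*$-algebra with unit $\Phi(1)$, and multiplication defines an equivariant $*$-homomorphism $A\otimes C\to\Asym A$. By Lemma~\ref{lem-universal}, we obtain an asymptotic morphism from $A\otimes C(Z)$ to $A$ that maps $a\otimes1$ to $a$. This is the required left inverse, and its existence implies that $\Def(G;A)=0$.
\end{proof}

If $G$ is discrete and $A\rtimes_rG$ is nuclear, then the action on $A$ is amenable \cite{AD87}. This completes the proof of the last theorem in the introduction.

\begin{remark}
Let $G$ be a simple Lie group as in the second theorem of the introduction. Theorem~\ref{thm-structure} shows that, up to a nilpotent operator, each element of $R(G)$ acts on the cokernel of the assembly map as multiplication by its index on invariant vectors. So a class outside the range of the assembly map, if there is one, must respond to tensor products in the way that the Kazhdan projection does in the full group $C^*$-algebra. Our methods do not show that no such class exists.
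\end{remark}

\begin{remark}
It would be interesting to know whether $I(G)=0$ for all real reductive groups. The tempered ideal would then be exactly $R(K)$, in close analogy with the main theorem of \cite{DH25}. The powers in our argument are introduced by the strata of the sphere of symbols and by the return from $E$-theory. To remove the first source, it seems that one would need a finer pseudodifferential calculus along the singular directions. The closing remark of \cite{DH25} calls for a refined calculus in higher rank for a different reason.
\end{remark}

\end{document}
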